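\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title{Global Rigidity of Non-Birefringent Media for the Time Harmonic Anisotropic Maxwell's Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study interior uniqueness for the time harmonic Maxwell's equations with smooth, independent, anisotropic permittivity and permeability. Measurements are made on an arbitrarily small part of the boundary, on which the Taylor series of the medium is known. We prove that two frequencies determine every medium with scalar wave impedance, and so every isotropic medium, up to a diffeomorphism among \emph{all} smooth anisotropic media. More generally, they determine the non-birefringent region adjacent to the measurement set, whatever lies beyond it. If the permeability is known, one frequency suffices and there is no diffeomorphism. In particular, no smooth non-magnetic anisotropic body is invisible, even at a single frequency. No analyticity, smallness, genericity or condition on rays is assumed. An explicit example shows that the number of frequencies is optimal.
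\end{abstract}

\noindent\textbf{Keywords:} Maxwell's equations, Inverse Problems, Anisotropic, Birefringence, Rigidity, Partial Data

\section{Introduction}\label{sec:intro}

Let $M$ be a compact, connected, oriented smooth $3$-manifold with boundary. A \emph{medium} on $M$ is a pair $(\hat\eps,\hat\mu)$ of smooth Riemannian metrics. We write $\eps=\ast_{\hat\eps}$ and $\mu=\ast_{\hat\mu}$ for their Hodge operators on $1$-forms. At the frequency $\omega>0$, the electric and magnetic $1$-forms satisfy
\begin{equation}\label{eq:Max}
\dd E=i\omega\mu H,\qquad \dd H=-i\omega\eps E .
\end{equation}
In oriented coordinates $\dd$ is the curl, and the permittivity $\eps$ and permeability $\mu$ are arbitrary real, symmetric, positive definite matrix functions.

Fix a nonempty connected open set $\Gamma\subset\partial M$, and let $\iota$ be the inclusion of $\partial M$. The measurements are the local Cauchy data
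\[
\mathcal C_\omega=\big\{(\iota^*E,\iota^*H)|_\Gamma:\ (E,H)\text{ is a smooth solution of \eqref{eq:Max}},\ \supp\iota^*E\subset\Gamma\big\}.
\]
Away from resonances this is the graph of the local admittance map. It does not change when the medium is pulled back by a diffeomorphism fixing $\Gamma$.

A medium has \emph{scalar impedance} at the points where $\mu$ is a multiple of $\eps$, and is \emph{birefringent} elsewhere. Isotropic media and their pullbacks have scalar impedance. We ask whether a birefringent medium can have the same measurements as a medium with scalar impedance. The answer is that it can at one frequency, and never at two.

\subsection{Literature Review}

The inverse problem was posed in \cite{SIC}. Uniqueness within the class of isotropic media was proved in \cite{OPS}; see \cite{CZ} for lower regularity and \cite{COS} for local data. Within the class of media with scalar impedance, uniqueness is known for admissible geometries \cite{KSU} and for time domain data \cite{KLS}. A real-analytic metric is recovered in \cite{Liu}. All these theorems assume that \emph{both} media being compared are non-birefringent.

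For independent $\eps$ and $\mu$, Holman and Torega \cite{HT} recover the tangential parts of $\hat\eps$ and $\hat\mu$ on the boundary. They recover the full boundary values where these tangential parts are not proportional. A generic recovery problem is considered in \cite{Cocan}. Media with scalar impedance belong to the proportional case, which is the exceptional one in \cite{HT}.

Rigidity theorems compare a special medium with a general one. For the anisotropic Calder\'on problem there are local results near Euclidean and conformally Euclidean metrics \cite{Lin,MS}. For wave equations we refer to \cite{ORS,ISY}.

Uniqueness in the smooth anisotropic Calder\'on problem is the subject of the recent preprint \cite{OA}. We use none of its theorems, but we follow its scheme: a mixed Green kernel is continued to the exterior of a thin tube around the diagonal, it transfers solutions from one medium to the other, and a continuity argument shrinks the tube. The continuation rests on the common basis method for separately harmonic functions \cite{Zeriahi}. Points are identified through the values of solutions, as in \cite{LLS,OA}.

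\subsection{Summary of Current Work}

Section \ref{sec:back} collects background material and Section \ref{sec:results} states the results. In Section \ref{sec:green} we pass from boundary data to Green kernels. Section \ref{sec:mixed} states a local continuation theorem and constructs the mixed kernel.

Two difficulties are absent from the scalar problem. First, the unknown medium has two characteristic cones. In Section \ref{sec:transfer} we bound the mixed kernel by a multiplier identity which tolerates both. It is based on the convexity of the distance function of a negatively curved conformal metric, and is in the spirit of interaction Morawetz estimates \cite{CKSTT}. Negative curvature plays a related role in \cite{PS}. Second, the linearised problem at one frequency has a kernel larger than the one caused by diffeomorphisms. In Section \ref{sec:algebra} we find the form of this obstruction, and show that a second frequency, or knowledge of $\mu$, removes it. Section \ref{sec:global} completes the proofs.

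We do not prove uniqueness inside birefringent regions. We also assume that the media agree to infinite order on $\Gamma$, which is automatic when the measurements are taken in a known surrounding medium.

\section{Background material}\label{sec:back}

\subsection{Notation and identities}

From now on $H$ stands for $i$ times the magnetic field. Then \eqref{eq:Max} reads $Lu=0$, where
\[
u=(E,H),\qquad Lu=(\dd H-\omega\eps E,\ \dd E-\omega\mu H).
\]
The operator $L$ is real and formally symmetric. Objects belonging to the second medium carry a prime. A \emph{solution} is a solution of $Lu=0$, unless the second medium is specified.

If $Lu=J$, then $\operatorname{div}\eps E$ and $\operatorname{div}\mu H$ are given by $\operatorname{div}J$. Since the curls are also given, we obtain the reduction of Leis \cite{Leis,EY}:
\begin{equation}\label{eq:Leis}
(\eps^{ij}\partial_i\partial_jE,\ \mu^{ij}\partial_i\partial_jH)=\mathcal B_1u+\mathcal B_2J ,
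\end{equation}
where $\mathcal B_k$ is a differential operator of order $k$. The principal part is diagonal and elliptic. Solutions therefore satisfy interior estimates, and unique continuation from open sets. The curl and divergence also express the derivative across any plane through the derivatives $\partial^\perp$ along it. Thus solutions satisfy
\begin{equation}\label{eq:perp}
|\partial u|\le C(|\partial^\perp u|+|u|).
\end{equation}

A \emph{bisolution} is a $6\times6$ matrix function $K(x,y)$ whose columns solve $Lu=0$ in $x$ and whose rows solve $L'u=0$ in $y$. Bisolutions also satisfy interior estimates and unique continuation.

\subsection{Propagation of smallness}

Let $A,N\subset B$ be bounded open subsets of $\mathbb R^3$. We say that $(A,N,B)$ \emph{has exponent} $\theta$ if all solutions in $L^2(B)$ satisfy
\[
\|u\|_{L^2(N)}\le C\|u\|_{L^2(A)}^{\theta}\|u\|_{L^2(B)}^{1-\theta}.
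\]
A function $\psi$ is \emph{admissible} at a point, for a metric, if at that point $\dd\psi\ne0$ and
\[
\Hess\psi(\nabla\psi,\nabla\psi)+\Hess\psi(v,v)>0\quad\text{whenever }v\perp\nabla\psi,\ |v|=|\nabla\psi|.
\]
This is H\"ormander's condition for a Carleman weight. It depends only on the conformal class of the metric.

\begin{lemma}\label{lem:three}
\textup{(i)} If $B$ is connected, $A\neq\emptyset$ and $N\Subset B$, then $(A,N,B)$ has a positive exponent.

\textup{(ii)} Let $\psi(0)=0$, and let $\psi$ be admissible at $0$ for $\hat\eps$ and $\hat\mu$. For small $a>0$, and then small $\delta>0$, put
\[
A=\{|x|<a,\ \psi>\delta\},\qquad B=\{|x|<a,\ \psi>-\delta+\delta^3\}.
\]
There is an open set $N\subset B$ such that $(A,N,B)$ has an exponent greater than $1/2$, and $(A,N,\{|x|<a\})$ has an exponent tending to $1$ as $\delta\to0$. The set $N$ contains a segment from $0$ to $A$ on which $\psi>0$ except at $0$.

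The sets, exponents and constants can be kept fixed under small smooth perturbations of the coefficients of \eqref{eq:Leis}.
\end{lemma}

\begin{proof}
For small $c$ and $a$, the function $\phi=\psi-c|x|^2$ is admissible on $\{|x|\le a\}$. Apply the Carleman estimate \cite[Theorem 8.3.1]{Hor} to each component of \eqref{eq:Leis} and absorb $\mathcal B_1$. For $\chi\in C_c^\infty(\{|x|<a\})$ and large $\tau$ we get
\[
\|e^{\tau\phi}\chi u\|_{L^2}\le C\|e^{\tau\phi}(|u|+|\partial u|)\|_{L^2(\supp\dd\chi)},
\]
uniformly under small perturbations. Part (i) follows as usual from radial weights and a chain of balls.

For (ii), put $\gamma=\delta^3$ and $N=\{|x|<a/2,\ \phi>-\gamma\}$. The required segment points along $\nabla\psi(0)$ and has length $O(\delta)$. Take $\chi=\chi_1(x)\chi_2(\psi)$, where $\chi_1=1$ for $|x|\le a/2$, and $\chi_2$ equals $1$ on $[-\delta+3\gamma,\delta+\gamma]$ and is supported in $[-\delta+2\gamma,\delta+2\gamma]$. Then $\chi=1$ on $N\setminus A$.

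Where $\chi_2'(\psi)\neq0$ we have $|\psi|\ge\delta/2$, and hence $c|x|^2\ge5\gamma$. So $\supp\dd\chi$ is the union of a compact subset of $A$ on which $\phi\le\delta-2\gamma$, and a compact subset of $B$ on which $\phi\le-\delta-2\gamma$. Interior estimates give
\[
\|u\|_{L^2(N)}\le Ce^{(\delta-\gamma)\tau}\|u\|_{L^2(A)}+Ce^{-(\delta+\gamma)\tau}\|u\|_{L^2(B)} .
\]
Optimising in $\tau$ gives the exponent $(\delta+\gamma)/2\delta$. If instead $\chi_2=1$ on $(-\infty,\delta+\gamma]$, the last term becomes $Ce^{-ca^2\tau/8}\|u\|_{L^2(|x|<a)}$. This gives the other exponent.
\end{proof}

\subsection{The distance function in negative curvature}

Let $\ell(x,y)$ be the distance function of a Riemannian metric. Suppose that it is smooth near $(x_0,y_0)$, where $x_0\ne y_0$. We identify the two tangent spaces by parallel transport along the minimising geodesic, and split vectors as $v=v^\parallel+v^\perp$ relative to this geodesic.

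\begin{lemma}\label{lem:dist}
Suppose that the sectional curvatures along the geodesic are at most $-\kappa$, where $0<\kappa\le\ell^{-2}$. Then, for $v=(v_1,v_2)$,
\begin{equation}\label{eq:hess}
5\Hess(\ell^2/2)(v,v)\ge|v_1-v_2|^2+\kappa\ell^2\big(|v_1^\perp|^2+|v_2^\perp|^2\big).
\end{equation}
Moreover, there are functions $\psi_1$, $\psi_2$ such that $\ell(x,y)-\ell(x_0,y_0)\ge\psi_1(x)+\psi_2(y)$ near $(x_0,y_0)$. At $x_0$ and $y_0$ respectively, they vanish, have unit gradient along the geodesic, and have Hessian $\frac{\kappa\ell}{15}(2|v^\perp|^2-|v^\parallel|^2)$. In particular they are admissible there.
\end{lemma}

\begin{proof}
Let $Y$ be the Jacobi field with end values $v_1^\perp$, $v_2^\perp$. By the second variation formula, $\Hess\ell(v,v)\ge\int_0^\ell(|Y'|^2+\kappa|Y|^2)$. Also
\[
|v_1^\perp-v_2^\perp|^2\le\ell\int|Y'|^2,\qquad |v_j^\perp|^2\le\frac2\ell\int|Y|^2+2\ell\int|Y'|^2 .
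\]
Hence $5\ell\Hess\ell(v,v)\ge|v_1^\perp-v_2^\perp|^2+\kappa\ell^2(|v_1^\perp|^2+|v_2^\perp|^2)$. Since $|\dd\ell(v)|=|v_1^\parallel-v_2^\parallel|$, this gives \eqref{eq:hess}. Choose $\psi_1,\psi_2$ with differentials $\dd_x\ell$, $\dd_y\ell$ and with the stated Hessians. Then $\ell-\psi_1-\psi_2$ has a nondegenerate minimum at $(x_0,y_0)$.
\end{proof}

\section{Results}\label{sec:results}

Suppose that a medium has scalar impedance near $\Gamma$. We denote by $M_0$ the largest connected open subset of $(M\setminus\partial M)\cup\Gamma$ which contains $\Gamma$ and on which the medium has scalar impedance.

\begin{theorem}[Rigidity at two frequencies]\label{thm:two}
Let $(\hat\eps,\hat\mu)$ and $(\hat\eps',\hat\mu')$ be smooth media on $M$ which agree to infinite order on $\Gamma$. Suppose that the first has scalar impedance near $\Gamma$, and that $\mathcal C_\omega=\mathcal C'_\omega$ for two distinct frequencies $\omega>0$. Then the second has scalar impedance near $\Gamma$, and there is a diffeomorphism $\Phi:M_0\to M_0'$ with
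\[\Phi|_\Gamma=\mathrm{Id},\qquad \Phi^*\hat\eps'=\hat\eps,\qquad\Phi^*\hat\mu'=\hat\mu .
\]
If the first medium has scalar impedance on all of $M$, then so does the second, and $\Phi$ extends to a diffeomorphism of $M$.
\end{theorem}

\begin{proof}See Section \ref{sec:pf12}.\end{proof}

So the changes of variables of transformation optics \cite{PSS} are the only way to imitate an isotropic body at two frequencies by a smooth medium. The theorem also determines, up to the same gauge, an unknown inhomogeneous background and the outer shape of any birefringent inclusions in it.

\begin{theorem}[Rigidity at one frequency for a known permeability]\label{thm:one}
Let two smooth media on $M$ agree to infinite order on $\Gamma$, and let the first have scalar impedance near $\Gamma$. If $\hat\mu=\hat\mu'$ and $\mathcal C_\omega=\mathcal C'_\omega$ for one frequency $\omega>0$, then $M_0=M_0'$ and $\hat\eps=\hat\eps'$ on $M_0$.
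\end{theorem}

\begin{proof}See Section \ref{sec:pf12}.\end{proof}

For example, let $M$ be a ball in $\mathbb R^3$ containing a non-magnetic scatterer, so that $\mu=I$. One frequency then determines any smooth scalar permittivity among all smooth matrix permittivities. The case $\eps=I$ shows that no such scatterer is invisible.

\begin{theorem}[Optimality]\label{thm:sharp}
For every $\omega>0$ there is a smooth medium on $\mathbb T^2\times[0,1]$ which is birefringent somewhere, equals the vacuum near the boundary, and has the same Cauchy data on the whole boundary as the vacuum at the frequency $\omega$.
\end{theorem}

\begin{proof}See Section \ref{sec:pf3}.\end{proof}

\section{Green Kernels and Jets of Solutions}\label{sec:green}

Assume the hypotheses of Theorem \ref{thm:two} or \ref{thm:one}, and let $\omega$ be one of the given frequencies. Enlarge $M$ to a smooth compact manifold $\tilde M$ by pushing the boundary outwards along the graph of a small nonnegative function in $C_c^\infty(\Gamma)$. We take its positivity set $P$ nonempty and connected, and call the added open set the \emph{cap}.

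Extend the first medium smoothly to the cap with scalar impedance, and use the same extension for the second. Both extended media are smooth. Fix a ball $U$ compactly contained in the cap. Multiply $\eps$ and $\eps'$ by $1+i\chi$, where $0\le\chi\in C_c^\infty(U)$ and $\chi\not\equiv0$. This affects only the lower order terms of \eqref{eq:Leis}.

\begin{lemma}\label{lem:green}
The problem $Lu=J$ in $\tilde M$, $\iota^*E=0$ on $\partial\tilde M$, has a solution operator $\G$ which is bounded on $L^2$ and symmetric for the bilinear pairing. In interior charts its kernel satisfies
\begin{equation}\label{eq:G}
|\partial^k G(x,y)|\le C_k|x-y|^{-3-k}.
\end{equation}
If $J\in C_c^\infty(U)$, then $\G J=\G'J$ on the cap.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero by the Maxwell compactness property \cite{Weck}, and smooth sources give fields that are smooth up to the boundary. If $J=0$, the imaginary part of $\int\dd(\bar E\wedge H)=0$ shows that $E=0$ where $\chi>0$. Then $u=0$ there, and so everywhere. Hence $\G$ exists. Symmetry follows from Stokes' theorem. Interior estimates in each variable, on balls of radius comparable to $|x-y|$, give \eqref{eq:G}.

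The restriction of $\G J$ to $M$ has Cauchy data in $\mathcal C_\omega=\mathcal C_\omega'$. Replace it on $M$ by a solution for the second medium with the same data. The tangential traces match on $P$, so the resulting field solves the problem for the second medium. It therefore equals $\G'J$.
\end{proof}

Let $\J^n_y$ be the space of $n$-jets of formal power series solutions at an interior point $y$.

\begin{lemma}\label{lem:jets}
The following statements hold for both media.

\textup{(i)} The elements of $\J^n_y$ with zero $(n-1)$-jet are exactly the pairs $(\dd p_1,\dd p_2)$, where $p_1$, $p_2$ are homogeneous polynomials of degree $n+1$, harmonic for $\eps(y)$ and $\mu(y)$ respectively. In particular $\J_y^0=\mathbb C^6$, and $\dim\J^n_y$ does not depend on $y$.

\textup{(ii)} Given elements of $\J^n$ at finitely many distinct interior points, there is $J\in C_c^\infty(U)$ such that $\G J$ has these jets.
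\end{lemma}

\begin{proof}
(i) Take $y=0$. The curl and divergence equations force the leading term of a formal solution to have the stated form. Conversely, suppose that $Lu$, $\operatorname{div}\eps E$ and $\operatorname{div}\mu H$ are $O(|x|^k)$. This holds with $k=n$ for $u=(\dd p_1,\dd p_2)$. Then $\operatorname{div}Lu=O(|x|^k)$, so the part of $Lu$ of degree $k$ is divergence free. A correction of degree $k+1$, solving constant coefficient div-curl systems, therefore improves $k$ to $k+1$. Iteration gives a formal solution.

(ii) Suppose that a distribution $S$ supported at the given points annihilates all these fields. Define $w=\G S$ by transposition. Then $w=0$ on $U$, so by unique continuation $w$ is supported at the points. Hence $S=Lw$ annihilates all formal solutions. Finite dimensional duality gives the claim.
\end{proof}

\section{The Local Problem and the Mixed Kernel}\label{sec:mixed}

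Consider two real media on a ball $\Omega\subset\mathbb R^3$ centred at $0$, which agree on $\Omega_-=\Omega\cap\{x_3<0\}$. A \emph{pair} $(u,u')$ consists of solutions on $\Omega$ for the two media which agree on $\Omega_-$. For each frequency under consideration we assume:
\begin{itemize}
\item[(G)] The media have Green kernels $G$, $G'$ as in Lemma \ref{lem:green}, written in interior charts, and $G=G'$ on $\Omega_-\times\Omega_-$.
\item[(J)] For every $n$, every element of $\J^n_0$ is the jet of the first member of a pair.
\end{itemize}

\begin{theorem}[Local continuation]\label{thm:local}
Suppose that the first medium has scalar impedance, and that one of the following holds.
\begin{itemize}
\item[(a)] There are two distinct frequencies. For one of them there are four pairs whose magnetic fields satisfy $H_4=\sum_{i=1}^3s_iH_i$ and $H_4'=\sum_{i=1}^3s_iH_i'$, where $(H_1,H_2,H_3)$ and $(\dd s_1,\dd s_2,\dd s_3)$ are coframes.
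\item[(b)] There is one frequency, and $\mu=\mu'$.
\end{itemize}
Then the media agree near $0$.
\end{theorem}

The proof is completed in Section \ref{sec:pflocal}. Write $\eps=\alpha^{-1}\ast_g$ and $\mu=\alpha\ast_g$, with a metric $g$ and a positive function $\alpha$. After a linear change of coordinates preserving $\{x_3<0\}$, and after shrinking $\Omega$, we have $g(0)=I$. By (G), the formula
\begin{equation}\label{eq:K}
K(x,y)=G(x,y)\ \text{ if }y_3<0,\qquad K(x,y)=G'(x,y)\ \text{ if }x_3<0
\end{equation}
defines a bisolution on $\{x\ne y,\ \min(x_3,y_3)<0\}$. We now continue it.

\subsection{Continuation of bisolutions}

\begin{lemma}\label{lem:cross}
Let $(A_1,N_1,B_1)$ have exponent $\theta_1$ for the first medium, and let $(A_2,N_2,B_2)$ have exponent $\theta_2$ for the second, where $\theta_1+\theta_2>1$. Let $K$ be an $L^2$ bisolution on $(A_1\times B_2)\cup(B_1\times A_2)$. Then there is a bisolution on $N_1\times N_2$, of $L^2$ norm at most $C\|K\|$, which equals $K$ where $y\in A_2$.
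\end{lemma}

\begin{proof}
Let $\mathcal X$ be the Hilbert space of $L^2$ solutions on $B_1$, let $Q:\mathcal X\to L^2(A_1)$ be restriction, and put $S=Q^*Q$. For $n\ge0$ let $\Pi_n$ be the spectral projection of $S$ onto $(e^{-2n-2},e^{-2n}]$.

The operator $S^{-1}\Pi_nQ^*$ has norm at most $e^{n+1}$. Applying it in the variable $x$ to $K|_{A_1\times B_2}$ gives a bisolution $K_n$ on $B_1\times B_2$, of norm at most $e^{n+1}\|K\|$. On $B_1\times A_2$ it equals $\Pi_nK$, and so has norm at most $\|K\|$. Hence $\|K_n\|_{B_1\times N_2}\le Ce^{n(1-\theta_2)}\|K\|$.

On the range of $\Pi_n$ we have $\|u\|_{N_1}\le Ce^{-n\theta_1}\|u\|_{B_1}$. Thus $\sum_n K_n$ converges geometrically on $N_1\times N_2$. The elements of $\ker S$ vanish on $N_1$, so the sum equals $K$ where $y\in A_2$.
\end{proof}

We say that a bisolution $K$ on an open set $O$ \emph{extends across} $p\in\partial O$ if there is a bisolution on a ball $B_p$ centred at $p$ which equals $K$ on $B_p\cap O$. Such extensions patch together on $O\cup\bigcup_p\frac13B_p$. Indeed, if $\frac13B_p$ meets $\frac13B_{p'}$, then the convex set $B_p\cap B_{p'}$ contains $p$ or $p'$. It therefore meets $O$, and unique continuation applies.

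\begin{lemma}\label{lem:ext}
Let $\psi_1$ be admissible at $x_0$ for $\hat\eps$ and $\hat\mu$, and let $\psi_2$ be admissible at $y_0$ for $\hat\eps'$ and $\hat\mu'$, with $\psi_1(x_0)=\psi_2(y_0)=0$. Suppose that $p=(x_0,y_0)\in\partial O$, that $O$ contains $\{\psi_1(x)+\psi_2(y)>0\}$ near $p$, and that $O$ meets small balls about $p$ in connected sets. Then every bisolution on $O$ extends across $p$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:three}(ii) to $\psi_1$ and $\psi_2$ with the same $\delta$. The set $(A_1\times B_2)\cup(B_1\times A_2)$ is relatively compact in $O$, and both exponents exceed $1/2$. Lemma \ref{lem:cross} gives a bisolution on $N_1\times N_2$. Keep $x=x_0$ and move $y$ along the segment from $A_2$ to $y_0$. By unique continuation the new bisolution equals the given one near this path. The two therefore agree on $B_p\cap O$ for a small ball $B_p$.
\end{proof}

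\subsection{Continuation to a fixed distance from the diagonal}

\begin{proposition}\label{prop:first}
For every $\eta>0$ there is $C$ such that, for all small $\rho>0$, the kernel \eqref{eq:K} continues to a bisolution on $\{|x|,|y|<10\rho,\ |x-y|>\eta\rho\}$, and $|K|\le C\rho^{-3}$ there.
\end{proposition}

\begin{proof}
Put $K^\rho(x,y)=\rho^3K(\rho x,\rho y)$. As $\rho\to0$, the rescaled homogeneous systems \eqref{eq:Leis} for both media converge smoothly on compact sets to the Laplace equation. For $t\ge0$ let
\[
O_t=\{x\ne y\}\setminus\{x_3\ge0,\ y_3\ge0,\ x_3y_3\ge t|x-y|^2\}.
\]
Call $t$ \emph{attainable} if, on every open $O'\Subset O_t$ and for all small $\rho$, there is a bisolution of the rescaled equations which equals $K^\rho$ on $O'\cap O_0$ and is bounded uniformly in $\rho$. By \eqref{eq:G}, the value $0$ is attainable. An increasing limit of attainable values is attainable. The sets $O_t$ exhaust $\{x\neq y\}$, so it suffices to show that an attainable $t$ can be increased. Let $p=(x_0,y_0)\in\partial O_t$, with $x_0\ne y_0$.

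Suppose that $t>0$. Near $p$, the set $O_t$ is $\{\ell>\ell(p)\}$, where $\ell$ is the hyperbolic distance in the upper half space. The hyperbolic metric is conformally Euclidean, so Lemmas \ref{lem:dist} and \ref{lem:ext} give an extension across $p$.

Suppose that $t=0$. By symmetry we may assume that $x_0$ lies in $\{x_3=0\}$. Choose a ball $A_2\Subset\{y_3<0\}$ and connected open sets $N_2\Subset B_2$, such that $N_2$ contains $A_2$ and $y_0$, and $x_0\notin\overline{B_2}$. Lemma \ref{lem:three}(i) gives an exponent $\theta_2>0$. Let $B_1$ be a small ball about $x_0$. Lemma \ref{lem:three}(ii), with $\psi=e^{-x_3}-1$, gives $A_1\Subset\{x_3<0\}$ and a ball $N_1$ about $x_0$, with an exponent $\theta_1>1-\theta_2$. Lemma \ref{lem:cross} now gives an extension across $p$, because $O_0\cap(N_1\times N_2)$ is connected.

In both cases the extension is constructed from the values on a compact subset of $O_t$, with a bound that is uniform for small $\rho$. The ball $B_p$ depends only on the limiting equation. It can therefore be chosen equivariantly under the group generated by dilations and horizontal translations, which acts freely on $\{x\neq y\}$.

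The set $\{x\neq y,\ x_3,y_3\ge0,\ t\le x_3y_3/|x-y|^2\le t+1\}$ is compact modulo this group. Hence $O_t\cup\bigcup_p\frac13B_p$ contains $O_{t'}$ for some $t'>t$. On a compact subset of $O_{t'}$ only finitely many of the balls are needed. Their patching, including the paths used for unique continuation, involves only a compact subset of $O_t$. Thus $t'$ is attainable.
\end{proof}

\section{The Transfer Operator}\label{sec:transfer}

\subsection{The quantities to be estimated}

By (J) and Lemma \ref{lem:jets}(i), the spaces $\J^n_y$ form smooth bundles near $0$. Fix finitely many pairs $(u_j,u_j')$ such that the jets of the $u_j$ span $\J^{61}$ near $0$. In case (a) we include the four given pairs. Put
\[
V_j=u_j'-u_j,\qquad f=\operatorname{diag}(\dot\eps,\dot\mu)=\operatorname{diag}(\eps'-\eps,\ \mu'-\mu).
\]
Then $L'=L-\omega f$ and $\omega fu_j=L'V_j$. Since the values of the $u_j$ span $\mathbb C^6$, the entries of $f$ are smooth combinations of the $V_j$ and their first derivatives.

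Choose a subfamily $(u_k)$ whose jets form a frame of $\J^{60}$. For a solution $u$, let $c_k(y)$ be the coefficients of its $60$-jet at $y$ in this frame. Define
\[
Ru(y)=\sum_kc_k(y)V_k(y),\qquad e_j=V_j-Ru_j .
\]
Thus $R$ is a differential operator of order $60$ whose coefficients vanish for $x_3\le0$. With two frequencies we make these choices for each. We write $V$ and $e$ for the collections of all the $V_j$ and $e_j$.

For a smooth function $h$ near $0$ which vanishes for $x_3\le0$, put
\[
h^\star(y)=\sup\{|h(y+v)|:\ 5|(v_1,v_2)|\le-v_3\}.
\]
The interpolation inequality between $C^0$ and $C^n$, on a truncated cone of fixed size and with $n$ large, gives
\begin{equation}\label{eq:interp}
(\partial^kh)^\star\le C(h^\star)^\theta\quad\text{near }0,\qquad\text{for all }k\text{ and all }\theta\in(0,1).
\end{equation}
Here $C$ depends on $h$, $k$ and $\theta$.

\subsection{A family of negatively curved metrics}

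Let $q_0$ and $\rho$ be small positive numbers, to be chosen in this order. Put
\[
\varphi(x)=|x/\rho+(0,0,1)|^{-1},\qquad D=\{\varphi>\tfrac14,\ x_3>-\tfrac\rho4\},\qquad D^+=\{\varphi>\tfrac15,\ x_3>-\tfrac\rho2\}.
\]
For $0<\sigma\le1$ define $\nu>0$, $q$, $r$ and $\hat g$ on $D^+$ by
\[
\varphi=\tfrac12-\exp(-\nu)+\sigma\nu,\qquad q=q_0\exp(-40\nu),\qquad r=\rho q,\qquad\hat g=r^{-2}g .
\]
The function $r$ decreases as $\varphi$ increases and as $\sigma$ decreases. It tends to $0$ with $\sigma$ on $\{\varphi>\frac12\}$, which is a neighbourhood of the origin. Since $\varphi<2$ on $D^+$, we also have
\begin{equation}\label{eq:q1}
q\ge q_1:=q_0\exp(-100)\qquad\text{if }\sigma=1\text{ or }\varphi\le\tfrac13 .
\end{equation}
In $D\cap\{x_3\ge0\}$ the function $\varphi$ increases in the directions $v$ used to define $h^\star$. Hence, for $k>0$,
\begin{equation}\label{eq:mono}
|h|\le Cr^k\text{ on }D\quad\Longrightarrow\quad h^\star\le Cr^k\text{ on }D .
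\end{equation}
The aim of this section is the following estimate.

\begin{proposition}\label{prop:transfer}
If $q_0$ and then $\rho$ are small enough, there is $C_1$, independent of $\rho$ and $\sigma$, such that the inequality
\begin{equation}\label{eq:H}
|V|\le r^{30}\quad\text{on }D
\end{equation}
implies $|e|\le C_1r^{61}$ on $D$.
\end{proposition}

We assume \eqref{eq:H} and treat each frequency separately. Constants $C$ and $c$ are independent of $q_0$, $\rho$ and $\sigma$. Constants $C_1$ may depend on $q_0$.

As a function of $\varphi$, we have $\frac12\le\nu'\le\exp\nu$ and $0\le\nu''\le\nu'^2$. Put $\lambda=40\nu'$, so that $20\le\lambda\le40q^{-1/40}$. Computing with the metric $\rho^{-2}g$, the sectional curvature of $\hat g$ on a plane $\Pi$ with unit normal $n$ is
\[
q^2\big(O(\rho^2)-\lambda\operatorname{tr}_\Pi\Hess\varphi-40\nu''|\nabla_\Pi\varphi|^2-\lambda^2(\partial_n\varphi)^2\big).
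\]
In the Euclidean limit $\rho\to0$, let $\vartheta$ be the angle between $n$ and $\nabla\varphi$. Then
\[
\operatorname{tr}_\Pi\Hess\varphi+20(\partial_n\varphi)^2=\varphi^3\big(1-3\cos^2\vartheta+20\varphi\cos^2\vartheta\big)\ge\varphi^3 .
\]
Therefore, for small $\rho$,
\begin{equation}\label{eq:curv}
-Cq^{7/4}\le\operatorname{Sec}(\hat g)\le-cq^2,\qquad|\dd\log q|_{\hat g}\le Cq^{7/8}.
\end{equation}

Let $\ell=\ell_\sigma$ be the distance function of $\hat g$. Fix $y\in D$ and write $q=q(y)$, $r=r(y)$. In the coordinates $q^{1/2}(x-y)/r$, the metric $q\hat g$ is $C^2$-close to the Euclidean metric on a large ball. So, for $0<\ell\le3q^{-1/2}$, the function $\ell$ is smooth, and the ratios $q(x)/q(y)$ and $r\ell/|x-y|$ lie in $[0.9,1.1]$. Lemma \ref{lem:dist} applies there with $\kappa=cq^2$. By the Hessian comparison theorem,
\begin{equation}\label{eq:lap}
|\Delta_x\ell-\Delta_y\ell|\le Cq^{7/4}\ell,\qquad|\nabla^2\ell|\le C/\ell .
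\end{equation}
Here and below, $\nabla$, $\Delta$ and norms of derivatives refer to $\hat g$ in each variable.

The metric $\hat g$ is a multiple of $\hat\eps$, and also of $\hat\mu$. Multiplying $\hat\eps'$ and $\hat\mu'$ by the same two factors gives two metrics, either of which we call $\hat g'$. By \eqref{eq:interp}, \eqref{eq:mono} and \eqref{eq:H}, we have on $D$
\begin{equation}\label{eq:close}
|\partial^kf|\le C_kr^{15},\qquad|\hat g'-\hat g|+|\nabla\hat g'|+|\nabla^2\hat g'|\le Cq^{10}.
\end{equation}

\subsection{Construction of the transfer operator}

\begin{lemma}\label{lem:tube}
The kernel $K$ continues to a bisolution on $\{|x|<10\rho\}\times D$ minus the tube $\{\ell\le\frac12\}$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:first} with $\eta=q_1/4$. For $\sigma\le\tau\le1$, let $O_\tau$ be the complement in $\{|x|<10\rho\}\times D$ of the diagonal and of
\[
S_\tau=\{y_3\ge0,\ |x-y|\le\eta\rho,\ \ell_\tau\le\tfrac12\}.
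\]
These open sets are connected and increase as $\tau$ decreases. By \eqref{eq:q1}, the condition $|x-y|\le\eta\rho$ implies $\ell_\tau<\frac12$ if $\tau=1$ or $\varphi(y)\le\frac13$. Thus $K$ is defined on $O_1$, and $\Sigma_\tau=S_\tau\cap\{\ell_\tau=\frac12\}$ is compact.

Let $\tau\in[\sigma,1]$ be the least value such that $K$ continues to $O_\tau$. The infimum is attained, since the continuations are unique and the sets are nested. Let $p\in\Sigma_\tau$. The functions of Lemma \ref{lem:dist} are admissible for the metric $\hat g$ with parameter $\tau$, with a margin $cq^2$. Inequality \eqref{eq:H} also holds for this parameter. So by \eqref{eq:close}, the function $\psi_2$ is admissible for both $\hat\eps'$ and $\hat\mu'$.

Near $p$, the set $O_\tau$ is the union of $\{\ell_\tau>\frac12\}$ and possibly of $\{y_3<0\}$ and $\{|x-y|>\eta\rho\}$. No two of these have opposite normals, so $O_\tau$ meets small balls about $p$ in connected sets. By Lemma \ref{lem:ext}, $K$ extends across $p$. Hence it extends to a neighbourhood of $\Sigma_\tau$. If $\tau>\sigma$, this continues $K$ to $O_{\tau'}$ for some $\tau'<\tau$, a contradiction.
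\end{proof}

Let $y\in D$, and let $u=(E,H)$ be a bounded solution on the Euclidean ball $B(y,4r)$. Poincar\'e's homotopy formula gives $E=\dd\phi+E_1$, with $|\phi|+|E_1|\le Cr\sup|u|$. Let $\chi$ equal $1$ on $B(y,2r)$, be supported in $B(y,3r)$, and satisfy $|\dd\chi|\le C/r$. Put $\tilde E=\dd(\chi\phi)+\chi E_1$, and define $\tilde H$ likewise. Then $\tilde u=u$ on $B(y,2r)$ and $|L\tilde u|\le C\sup|u|$. Define
\[
T_yu=\int K(x,y)^TL\tilde u(x)\,dx .
\]
Since $L_xK=0$, we may replace $\tilde u$ by any compactly supported field equal to $u$ near $\{\ell(\cdot,y)\le\frac12\}$. Hence $T_yu$ is a solution for the second medium as a function of $y$. It equals $u(y)$ for $y_3<0$, by \eqref{eq:K}. Unique continuation gives
\begin{equation}\label{eq:T}
T_yu_j=u_j'(y),\qquad T_y[G(\cdot,x)]=K(x,y)^T\quad\text{for }|x-y|>4r .
\end{equation}
For the second identity, first take $x_3<-\rho$ and continue in $y$. Then fix $y$ and continue in $x$.

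Put $Z=K-G$, which vanishes for $y_3\le0$, and
\[
m(y)=\int_{2r\le|x-y|\le3r}|Z(x,y)|\,dx .
\]
Since $u(y)=\int G(x,y)^TL\tilde u\,dx$, we have
\begin{equation}\label{eq:m}
|T_yu-u(y)|\le Cm(y)\sup_{B(y,4r)}|u| .
\end{equation}
Subtract from $u$ a combination of the $u_j$ with the same $9$-jet at $y$. Taylor's formula, \eqref{eq:H}, \eqref{eq:T} and \eqref{eq:m} give
\begin{equation}\label{eq:ten}
|T_yu-u(y)|\le C(1+m(y))\,r^{10}\|u\|_{C^{10}(B(y,4r))}.
\end{equation}
Applying \eqref{eq:m} to $u_j-\sum_kc_k(y)u_k$, whose $60$-jet at $y$ is zero, gives
\begin{equation}\label{eq:e}
|e_j(y)|\le Cm(y)\,r^{61}.
\end{equation}
It remains to bound $m$.

\subsection{The multiplier estimate}

Let $\mathcal R=\{y\in D,\ 1\le\ell<3q^{-1/2}\}$, where $q=q(y)$. From now on, integrals in this section use the volume of $\hat g$ in each variable. The operator $\Delta'_y$ acts on each matrix entry as the Laplacian of one of the two metrics $\hat g'$, according as the entry is electric or magnetic in $y$.

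\begin{lemma}\label{lem:mor}
Let $w$ be a smooth matrix function with compact support in $\mathcal R$. The support may meet $\{\ell=1\}$. Suppose that, for some $F\ge0$,
\begin{equation}\label{eq:w}
\begin{split}
|\Delta_xw|+|\Delta'_yw|&\le C\big(\rho q|\nabla w|+q^{7/4}|w|\big)+F,\\
|\nabla_xw|&\le C\big(|\nabla_x^\perp w|+q^{7/8}|w|\big)+F .
\end{split}
\end{equation}
If $q_0$ and $\rho$ are small, then $\int_{\mathcal R}q^2|w|^2\le C\int_{\mathcal R}\ell^2F^2$.
\end{lemma}

\begin{proof}
We work with the real and imaginary parts of the entries, and sum over them. Put $\Psi=\ell^2/2$, $v=(v_1,v_2)=(\nabla_xw,-\nabla_yw)$, and
\[
\mathcal E=|v_1-v_2|^2+q^2\ell^2|\nabla w|^2+q^2|w|^2 .
\]
Hardy's inequality $\int_1^\infty h^2\ell^2\,d\ell\le\frac49\int_1^\infty h'^2\ell^4\,d\ell$ holds for $h$ vanishing at large $\ell$, with no condition at $\ell=1$. In polar coordinates about $y$ it gives $\int q^2|w|^2\le C\int q^2\ell^2|\nabla w|^2$. Combining this with \eqref{eq:hess}, the second line of \eqref{eq:w} and $\ell\le3q^{-1/2}$, we get
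\begin{equation}\label{eq:coer}
\int\mathcal E\le C\int\Hess\Psi(v,v)+Cq_0^{3/4}\int\mathcal E+C\int F^2 .
\end{equation}

For each entry, define a metric $\mathsf G$ of signature $(3,3)$ by
\[
\mathsf G^{-1}=\hat g^{-1}(x)\oplus\big(-|\dd_y\ell|_{\hat g'}^{-2}\,\hat g'^{-1}(y)\big).
\]
The factor makes $\dd\Psi$ exactly null. Let $\mathsf D$ and $\Box$ be the gradient and the Laplacian of $\mathsf G$, and put $\mathsf X=\mathsf D\Psi$. Then
\[
\operatorname{div}_{\mathsf G}\Big((\mathsf Xw)\mathsf Dw-\tfrac12\mathsf G(\mathsf Dw,\mathsf Dw)\mathsf X\Big)
=(\Box w)(\mathsf Xw)+\Hess_{\mathsf G}\Psi(\mathsf Dw,\mathsf Dw)-\tfrac12(\Box\Psi)\,\mathsf G(\mathsf Dw,\mathsf Dw).
\]
Since $\mathsf X\Psi=0$, the value of $\dd\Psi$ on the vector field in brackets is $(\mathsf Xw)^2\ge0$. The integral of the left side over $\{\ell\ge1\}$, for the volume of $\mathsf G$, is therefore at most zero.

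By \eqref{eq:lap} and \eqref{eq:close}, $\mathsf G$ differs from $\hat g\oplus(-\hat g)$ by $O(q^{10})$ in $C^1$. The latter metric has the product connection. For it, the gradient of $w$ is $v$, and
\[
|\mathsf Xw|\le\ell|v_1-v_2|,\qquad|\mathsf G(v,v)|\le C|v_1-v_2||\nabla w|,\qquad|\Box\Psi|\le Cq^{7/4}\ell^2 .
\]
The last bound is \eqref{eq:lap}. Passing from one metric to the other costs at most $Cq\mathcal E+C\ell^2F^2$ in the integrand. Using the first line of \eqref{eq:w}, we obtain
\[
\int\Hess\Psi(v,v)\le C\int|v_1-v_2|\Big((\rho q\ell+q^{7/4}\ell^2)|\nabla w|+q^{7/4}\ell|w|+\ell F\Big)+C\int(q\mathcal E+\ell^2F^2).
\]
As $q^{7/4}\ell\le3q_0^{1/4}q$, the right side is at most
\[
C(\rho+q_0^{1/4})\int\mathcal E+C\int\big(\mathcal E^{1/2}\ell F+\ell^2F^2\big).
\]
Inserting this in \eqref{eq:coer} and absorbing the terms in $\mathcal E$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:transfer}}

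Put $w=\rho^3\big(q(x)q(y)\big)^{1/2}Z$. We have $L_xZ=0$, and the rows of $Z$ satisfy $L'_yZ=\omega fG$. By the conformal covariance of the Laplacian in dimension three and \eqref{eq:curv},
\[
\Delta(r^{1/2}h)=r^{5/2}\Delta_gh+O(q^{7/4})\,r^{1/2}h ,
\]
and similarly for $\hat g'$. So \eqref{eq:Leis}, \eqref{eq:perp}, \eqref{eq:G} and \eqref{eq:close} show that $w$ satisfies \eqref{eq:w} with $F=Cq^{10}$. In particular, $w$ satisfies uniform interior elliptic estimates on balls of fixed $\hat g$-radius.

Let $I$ be the integral of $q^2|w|^2$ over $\{y\in D,\ 1\le\ell\le4\}$. Where $\varphi(y)\le\frac13$ and $\ell\ge1$, Proposition \ref{prop:first} and \eqref{eq:q1} give $|w|+|\nabla w|\le C_1$. With Lemma \ref{lem:tube}, this shows that $I$ is finite. Since $dx$ is comparable to $r^3$ times the volume of $\hat g$, we have $m(y)\le Cq^2\int_{1\le\ell\le4}|w(\cdot,y)|$. Hence
\begin{equation}\label{eq:mI}
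\int_Dq^{-2}m^2\le CI,\qquad\text{and also}\qquad\int_Dq^3\le C .
\end{equation}
Apply \eqref{eq:ten} to $G(\cdot,x)$. By \eqref{eq:T} and \eqref{eq:G}, $|Z|\le C(1+m)r^{10}|x-y|^{-13}$ for $|x-y|\ge8r$. Thus
\begin{equation}\label{eq:outer}
|w|\le C(1+m(y))\,q^{9/2}\qquad\text{for }\tfrac12q^{-1/2}\le\ell\le3q^{-1/2}.
\end{equation}

Now apply Lemma \ref{lem:mor} to $\chi_1(q^{1/2}\ell)\chi_2(\varphi(y))w$. Here $\chi_1$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, while $\chi_2$ equals $1$ on $[\frac13,\infty)$ and vanishes on $[0,\frac3{10}]$. The support is compact because $w=0$ for $y_3\le0$. The cutoffs add $C(|w|+|\nabla w|)$ to $F$ where they are not constant.

The part of this set where $\varphi(y)\le\frac13$ contributes at most $C_1$. On the rest we use \eqref{eq:outer}, together with the interior $L^2$ estimate for $\nabla w$. There $\ell^2\le9q^{-1}$, and the $x$-volume is at most $Cq^{-3/2}$. With \eqref{eq:mI}, this gives
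\[
I\le C_1+C\int_Dq^{13/2}(1+m^2)\le C_1+Cq_0^8I .
\]
So $I\le C_1$ if $q_0$ is small. Interior estimates then give $|w|\le C_1q^{-1}$ for $2r\le|x-y|\le3r$. Hence $m\le C_1$, and \eqref{eq:e} completes the proof.\qed

\section{Approximate Intertwining Operators}\label{sec:algebra}

Up to the errors $e$, the operator $1+R$ maps solutions for the first medium to solutions for the second. We show that this forces $V$ to be small. No parameters occur in the next statement.

\begin{proposition}\label{prop:alg}
Under the hypotheses of Theorem \ref{thm:local}, $V^\star\le C(e^\star)^{3/4}$ near $0$.
\end{proposition}

Consider germs at $0$ of smooth functions which vanish for $x_3\le0$. Let $\I$ consist of those germs $h$ such that, for every $\theta\in(0,1)$,
\[
h^\star\le C_\theta\big(e^\star+(V^\star)^2\big)^\theta\quad\text{near }0 .
\]
This set is a module over the smooth germs. By \eqref{eq:interp} it is closed under differentiation, and it contains the products of entries of $f$ with coefficients of $R$. We write $\equiv$ for equality modulo $\I$, componentwise.

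From $L'(u_j+Ru_j+e_j)=0$ we get $LRu_j\equiv\omega fu_j$. The jets of the $u_j$ span $\J^{61}$, so
\begin{equation}\label{eq:lin}
LRu\equiv\omega fu\qquad\text{for every solution }u .
\end{equation}
If a differential operator of order $n$ maps all solutions into $\I$, then its restriction to the bundle $\J^n$ has coefficients in $\I$. We use this fact repeatedly.

\subsection{Reduction to first order}

The next lemma expresses the fact that the conformal Killing operator has finite type \cite{DS}. Its use parallels the classification of symmetries of the Laplacian \cite{East}.

\begin{lemma}\label{lem:ck}
Let $a$ be a finite collection of trace-free symmetric tensor fields of rank $n\ge0$ for $g$, vanishing for $x_3\le0$. Suppose that the trace-free symmetric part of $\nabla^ga$ is congruent to a linear expression in $a$ with smooth coefficients. Then $a\equiv0$.
\end{lemma}

\begin{proof}
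Write the hypothesis as $\mathcal Da\equiv0$. Identify trace-free symmetric tensors with homogeneous polynomials on the complex null cone $\{\zeta\cdot\zeta=0\}\subset\mathbb C^3$. The principal symbol of $\mathcal D$ is multiplication by $\xi\cdot\zeta$. The cone is irreducible and spans $\mathbb C^3$, so this symbol is injective for every complex $\xi\ne0$.

By the Nullstellensatz, for some $k$ the rows of the symbol at $x=0$ generate all row vectors of homogeneous polynomials in $\xi$ of degree $k$. This remains true for $x$ near $0$. Hence each derivative of $a$ of order $k$ is a smooth combination of derivatives of $\mathcal Da$ and of $a$ of order less than $k$. Gronwall's inequality on vertical segments, starting from $x_3=0$, gives $a^\star\le C\sum_{i<k}(\partial^i\mathcal Da)^\star$.
\end{proof}

In this section $\nabla$ is the connection of $g$. By Lemma \ref{lem:jets}(i), the trace-free symmetric parts of $\nabla^iE$ and $\nabla^iH$, for $i\le n$, are linear coordinates on $\J^n$. So on solutions
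\[
Ru=\sum_{i\le n}\big(a_i\cdot\nabla^iE+b_i\cdot\nabla^iH\big),\qquad n=60,
\]
where $a_i$, $b_i$ are $\mathbb C^6$-valued trace-free symmetric tensors of rank $i+1$.

By \eqref{eq:Leis} and \eqref{eq:lin}, $\Delta_gRu$ is congruent to a first order expression in $Ru$ plus a second order expression in $u$. On solutions, $\Delta_g\nabla^iu$ has order at most $i+1$. If $n\ge2$, the terms of order $n+1$ therefore consist of $2\nabla a_n\cdot\nabla^{n+1}E+2\nabla b_n\cdot\nabla^{n+1}H$ and of terms linear in $(a_n,b_n)$. Lemma \ref{lem:ck} gives $a_n\equiv b_n\equiv0$. By descending induction, $R$ is congruent to a first order operator.

\subsection{First order operators}

\begin{lemma}\label{lem:first}
Write $Ru=(\dot E,\dot H)$. There are vector fields $X$, $Y$ and a function $a$, all vanishing for $x_3\le0$, such that
\begin{gather}
\dot E\equiv\dd\,i_XE+\omega\,i_Y\mu H+aE,\qquad\dot H\equiv\dd\,i_YH+\omega\,i_X\eps E-aH,\label{eq:R}\\
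\dot\eps\equiv\Lie_X\eps-2a\eps,\qquad\dot\mu\equiv\Lie_Y\mu+2a\mu,\qquad\dd a\equiv\omega^2(Y-X)^\flat.\label{eq:kernel}
\end{gather}
\end{lemma}

\begin{proof}
Equation \eqref{eq:lin} reads
\begin{equation}\label{eq:lin2}
\dd\dot E\equiv\omega\mu\dot H+\omega\dot\mu H,\qquad\dd\dot H\equiv\omega\eps\dot E+\omega\dot\eps E .
\end{equation}
We use the following fact. Let $p(\zeta)$ be a vector of homogeneous polynomials of degree $k\ge1$, with $\zeta\wedge p(\zeta)=0$ on the null cone. Then $p(\zeta)=p_0(\zeta)\zeta$ on the cone, for a polynomial $p_0$ of degree $k-1$. Indeed, $p_0$ is a section of $\mathcal O(k-1)$ on a plane conic, and every such section is the restriction of a polynomial. In an orthonormal frame this is a statement about fixed linear maps, so it also holds modulo $\I$.

Apply this with $k=2$ to the second order terms of \eqref{eq:lin2}, evaluated on jets whose top part is $\zeta\otimes\zeta\otimes\zeta$. We find vector fields $X,\tilde X,Y,\tilde Y$, and expressions $Q,\tilde Q$ of order zero in $u$, such that
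\begin{align*}
\dot E&\equiv\dd(i_XE+i_{\tilde X}H)+\omega(i_Y\mu H+i_{\tilde Y}\mu E)+Q,\\
\dot H&\equiv\dd(i_YH+i_{\tilde Y}E)+\omega(i_X\eps E+i_{\tilde X}\eps H)+\tilde Q .
\end{align*}
For any $1$-form $F$, Cartan's formula and the relations $\eps=\alpha^{-1}\ast_g$, $\mu=\alpha\ast_g$ give
\[
\dd\,i_Y\mu F-\mu\,\dd\,i_YF=(\Lie_Y\mu)F+\mu\,i_Y\dd F-i_Y\dd(\mu F),\qquad\mu\,i_Y\eps F=-Y^\flat\wedge F .
\]
On solutions, $\dd(\mu H)=0$ and $\dd(\mu E)=\dd(\alpha^2)\wedge\eps E$. The first equation of \eqref{eq:lin2} thus becomes
\begin{equation}\label{eq:Q}
\begin{split}
\dd Q&+\omega(\Lie_Y\mu)H+\omega(\Lie_{\tilde Y}\mu)E+\omega^2(X-Y)^\flat\wedge E-\omega\,i_{\tilde Y}\big(\dd(\alpha^2)\wedge\eps E\big)\\
&+\omega^2\mu\big(i_{\tilde Y}\mu H-i_{\tilde X}\eps H\big)\equiv\omega\mu\tilde Q+\omega\dot\mu H .
\end{split}
\end{equation}
Only $\dd Q$ contains derivatives of $u$. The fact above, with $k=1$, gives $Q\equiv aE+bH$ for scalar functions $a$, $b$. Symmetrically, $\tilde Q\equiv\tilde aH+\tilde bE$. Then
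\[
\dd Q\equiv\dd a\wedge E+\dd b\wedge H+\omega a\mu H+\omega b\eps E .
\]

The values of $E$ and $H$ at a point are arbitrary, so we may compare their coefficients in \eqref{eq:Q}. Using $\ast_g$, regard these coefficients as matrices. Wedge products are antisymmetric, $\eps$ and $\mu$ are scalar, and $\dot\mu$ and the Lie derivatives of $\mu$ are symmetric.

The trace-free symmetric part of the coefficient of $E$ is an equation for $\tilde Y$ of the kind in Lemma \ref{lem:ck}. Hence $\tilde Y\equiv0$, and symmetrically $\tilde X\equiv0$. The remaining parts of the two coefficients give
\[
\dd a\equiv\omega^2(Y-X)^\flat,\qquad\dd b\equiv0,\qquad\dot\mu\equiv\Lie_Y\mu+(a-\tilde a)\mu .
\]
The second equation of \eqref{eq:lin2} gives, in the same way,
\[
\dd\tilde a\equiv\omega^2(X-Y)^\flat,\qquad\dd\tilde b\equiv0,\qquad\dot\eps\equiv\Lie_X\eps+(\tilde a-a)\eps .
\]
By Lemma \ref{lem:ck} with $n=0$, we have $b\equiv\tilde b\equiv a+\tilde a\equiv0$.
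\end{proof}

Relations \eqref{eq:kernel} describe the obstruction at one frequency. Besides the infinitesimal diffeomorphisms, for which $X=Y$, they contain an arbitrary function $a$.

\subsection{Proof of Proposition \ref{prop:alg}}

We first note that
\begin{equation}\label{eq:killing}
\Lie_Y\mu+2a\mu\equiv0\quad\Longrightarrow\quad Y\equiv0,\ a\equiv0,
\end{equation}
by Lemma \ref{lem:ck} applied to the trace-free part. The same holds with $\eps$ in place of $\mu$.

In case (b) we have $\dot\mu=0$. So $Y\equiv0$ and $a\equiv0$, and then $X\equiv0$ by \eqref{eq:kernel}. Hence $Ru\equiv0$.

In case (a), Lemma \ref{lem:first} gives $(X_k,Y_k,a_k)$ for the frequency $\omega_k$, $k=1,2$. The tensors $\dot\eps$ and $\dot\mu$ do not depend on $k$. By \eqref{eq:killing}, the two triples are congruent, and we drop the index. The last relation of \eqref{eq:kernel} gives $(\omega_1^2-\omega_2^2)(Y-X)\equiv0$. Thus $X\equiv Y$ and $a\equiv0$, and \eqref{eq:R} becomes $Ru\equiv\Lie_Xu$.

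In particular $H_i'-H_i\equiv\Lie_XH_i$ for the four given pairs. Therefore
\[
0\equiv\Lie_XH_4-\sum_{i=1}^3s_i\Lie_XH_i=\sum_{i=1}^3(Xs_i)H_i .
\]
By the coframe conditions $X\equiv0$, and again $Ru\equiv0$.

In both cases $V_j=Ru_j+e_j\equiv0$. So $V^\star\le C(e^\star)^{3/4}+C(V^\star)^{3/2}$ near $0$. Since $V^\star$ tends to zero at the origin, the last term can be absorbed.\qed

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:pflocal}

Fix $q_0$ as in Proposition \ref{prop:transfer}. The function $V$ vanishes to infinite order at $0$. By \eqref{eq:q1}, inequality \eqref{eq:H} therefore holds for $\sigma=1$ if $\rho$ is small.

Suppose that \eqref{eq:H} holds for some $\sigma$. Propositions \ref{prop:transfer} and \ref{prop:alg}, with \eqref{eq:mono}, give $|V|\le C_1r^{45}$ on $D$. Here $C_1$ is independent of $\rho$ and $\sigma$. Since $r\le\rho$, this is at most $\frac12r^{30}$ once $\rho$ is fixed small enough.

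The set of $\sigma\in(0,1]$ for which \eqref{eq:H} holds is thus nonempty, closed and open. Letting $\sigma\to0$ gives $V=0$ on $D\cap\{\varphi>\frac12\}$. Hence $f=0$ near the origin.\qed

\section{Global Recovery and Optimality}\label{sec:global}

\subsection{Proof of Theorems \ref{thm:two} and \ref{thm:one}}\label{sec:pf12}

We return to the setting of Section \ref{sec:green} and begin with Theorem \ref{thm:two}. A \emph{matching map} is an orientation preserving diffeomorphism $\Phi$ between interior open subsets of $\tilde M$ with two properties. It pulls the second medium back to the first, and
\begin{equation}\label{eq:match}
\Phi^*\G'J=\G J\qquad\text{for all }J\in C_c^\infty(U)\text{ and both frequencies.}
\end{equation}
By Lemma \ref{lem:green}, the identity on the cap is a matching map.

By Lemma \ref{lem:jets}(ii), for either medium an interior point is determined by the set of sources whose fields vanish there. So all matching maps patch together to one injective map $\Phi$. Let $W$ be the component of its domain which contains the cap.

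The Green kernels correspond under $\Phi$ on $W\times W$. Indeed, for $S\in C_c^\infty(W)$ the field $\G S-\Phi^*\G'\Phi_*S$ is a solution on $W$. It vanishes on $U$ by \eqref{eq:match} and symmetry, and hence on $W$.

Let $\tilde M_0$ be the largest connected interior open set which contains the cap and on which the first medium has scalar impedance. We claim that $\tilde M_0\subset W$. Otherwise there is a coordinate ball $B\subset W$ with a boundary point $p\in\tilde M_0\setminus W$.

The map $\Phi$ is an isometry from $\hat\eps$ to $\hat\eps'$, so $\Phi|_B$ has a limit $p'\in\tilde M$ at $p$. Along a subsequence its differential converges to an invertible map. By \eqref{eq:match} and Lemma \ref{lem:jets}, the values $(\G'J)(p')$ fill $\mathbb C^6$. At a boundary point the tangential electric field vanishes, so $p'$ is interior. Also $p'\notin\Phi(W)$, since the sources whose fields vanish at $p$ determine $p$. In particular, neither $p$ nor $p'$ lies in the cap.

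Near $p$ and $p'$ the equations are real and have no sources. Take four sources at the first frequency, and let $H_i$, $H_i'$ be the real parts of their magnetic fields. Consider the condition that $H_1,H_2,H_3$ form a coframe at $p$, and that the coefficients $s=(s_1,s_2,s_3)$ of $H_4$ in this coframe are coordinates near $p$.

This condition is the nonvanishing of a real polynomial in the sources. The polynomial is not zero: by Lemma \ref{lem:jets}, we can give $H_4$ the $1$-jet of the differential of a nondegenerate harmonic quadratic form. The same holds at $p'$ for the second medium. We can therefore satisfy both conditions with one choice of sources.

By \eqref{eq:match}, $s'\circ\Phi=s$ on $B$ near $p$. So $s'^{-1}\circ s$ is a diffeomorphism near $p$ which extends $\Phi|_B$. Pull back the second medium by it, and choose coordinates centred at $p$ in which $B$ is $\{x_3<0\}$. Then (G), (J) and (a) hold. By Theorem \ref{thm:local} the media agree near $p$. By unique continuation, so do the fields in \eqref{eq:match}. Hence $p\in W$, a contradiction.

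The image $\Phi(\tilde M_0)$ lies in the corresponding set $\tilde M_0'$. Exchanging the media gives the inverse map, so $\Phi(\tilde M_0)=\tilde M_0'$. The map $\Phi$ is the identity on the cap, and so on $P$.

Now let $P$ exhaust $\Gamma$. The maps obtained from two nested sets $P$ are isometries fixing a common boundary patch. They agree near that patch, by boundary normal coordinates, and so on the connected set $M_0\setminus\partial M$. This gives the diffeomorphism $\Phi:M_0\to M_0'$ fixing $\Gamma$.

Suppose finally that the first medium has scalar impedance everywhere. Let $\Phi(x_n)$ converge to an interior point of $\tilde M$. The argument used for $p'$ shows that every limit point of $x_n$ is interior. Thus the image of $\Phi$ is open and closed in the interior, and $\Phi$ is an isometry between the interiors. It extends to the metric completions and preserves the distance to the boundary. In boundary normal coordinates it is therefore a product, so the extension is a diffeomorphism. This proves Theorem \ref{thm:two}.

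For Theorem \ref{thm:one}, use one frequency and allow only restrictions of the identity as matching maps. Then $p'=p$, no change of coordinates by $s$ is needed, and case (b) of Theorem \ref{thm:local} applies.\qed

\subsection{Proof of Theorem \ref{thm:sharp}}\label{sec:pf3}

Write $z=x_3\in[0,1]$. Let $t(z)$ be a diffeomorphism of $[0,1]$ such that $\vartheta=\omega(z-t)$ vanishes near the end points, is odd about $\frac12$, is not identically zero, and satisfies $|\vartheta|<\pi/2$. Define
\[
a=\exp\Big(-\omega\int_0^z\tan\vartheta\Big),\qquad b=\frac{\cos\vartheta}{a},\qquad\mu=a^{-2}I,\qquad\eps=b^{-2}\operatorname{diag}(t_z,t_z,1/t_z).
\]
This medium is the vacuum near the boundary, and is birefringent where $t_z\ne1$.

Consider a Fourier mode with horizontal wave vector $k$. Let $u(z)$ and $h(z)$ be the components of $E$ and $H$ along a horizontal unit vector orthogonal to $k$. The other components are determined by $u$, $h$ and their first derivatives. Maxwell's equations reduce to
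\[
(a^2u_z)_z+\big(\omega^2t_zb^{-2}-|k|^2a^2\big)u=0,\qquad(b^2h_t)_t+\big(\omega^2z_ta^{-2}-|k|^2b^2\big)h=0 .
\]
We have $a_z/a=-\omega\tan\vartheta$ and $b_t/b=\omega\tan\vartheta$. Differentiating again and using $ab=\cos\vartheta$,
\[
\frac{a_{zz}}a=\frac{\omega^2t_z}{(ab)^2}-\omega^2,\qquad\frac{b_{tt}}b=\frac{\omega^2z_t}{(ab)^2}-\omega^2 .
\]
The two equations are therefore equivalent to
\[
(au)_{zz}+(\omega^2-|k|^2)au=0,\qquad(bh)_{tt}+(\omega^2-|k|^2)bh=0 .
\]
These are the equations of the vacuum. The substitution does not depend on $k$, so it gives a bijection between the smooth solutions for the two media. Near the boundary it is the identity. Hence the Cauchy data agree.\qed

\end{document}
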